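\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\Oo}{\mathcal O}
\newcommand{\bu}{\mathbf u}
\newcommand{\tv}{\mathtt v}
\newcommand{\sU}{\mathsf U}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{hyp}{Assumptions}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
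\newtheorem{rema}[theo]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Wave breaking for semi-classical Schr\"odinger equations]
{Geometric optics and universality of wave breaking for semi-classical Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The semi-classical limit of a defocusing nonlinear Schr\"odinger equation is given by the compressible Euler equation, as long as the latter has a smooth solution. We describe the wave function up to and across the formation of a generic shock, in every space dimension and for every smooth nonlinearity with positive derivative. Near the breaking point, density and velocity are given at order $h^{2/7}$ by one universal function, the real pole-free solution of the second equation in the Painlev\'e~I hierarchy. In dimension one, this is Dubrovin's universality conjecture for these equations. The proof does not require the equation to be integrable, and also applies to generalized Korteweg--de Vries equations.
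\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Our subject is the behavior as $h\to0$ of the solution to
\begin{equation}\label{eq:nls}
ih\p_tu^h+\frac{h^2}{2}\Delta u^h=f\left(|u^h|^2\right)u^h\quad;\quad u^h(0,x)=a_0(x)e^{i\phi_0(x)/h},
\end{equation}
with $x\in\R^n$, $n\ge1$. Geometric optics predicts that $u^h$ is close to $ae^{i\phi/h}$, where
\begin{equation}\label{eq:euler}
\begin{aligned}
\p_t\phi+\tfrac12|\nabla\phi|^2+f(a^2)&=0\quad;\quad\phi_{|t=0}=\phi_0,\\
\p_ta+\nabla\phi\cdot\nabla a+\tfrac12a\Delta\phi&=0\quad;\quad a_{|t=0}=a_0.
\end{aligned}
\end{equation}
This is the isentropic Euler equation for $(\rho,v)=(a^2,\nabla\phi)$. The prediction is known to be correct on compact time intervals where the solution to \eqref{eq:euler} is smooth \cite{Ge,Gr} (see also \cite{AC,CR09}), and the instability results of R.~Carles \cite{Ca} rest on this fact. However, solutions to \eqref{eq:euler} form shocks, and these estimates degenerate as the first shock is approached. For the cubic equation with $n=1$, inverse scattering gives the weak limit at later times \cite{JLM}; this tool is not available for other equations.

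B.~Dubrovin \cite{Du} conjectured that the way small dispersion resolves a nascent shock depends neither on the data nor on the equation, integrable or not. We prove this for \eqref{eq:nls}, in any dimension.

\begin{hyp}
We have $f\in C^\infty(\R_+;\R)$ and $f'>0$. The functions $a_0,\phi_0$ are real-valued and independent of $h$. For some constant $a_\infty\ge0$, both $a_0-a_\infty$ and $\nabla\phi_0$ belong to $H^\infty=\bigcap_kH^k(\R^n)$. We normalize $f$ by $f(a_\infty^2)=0$.
\end{hyp}

\begin{nota}
We write $A\lesssim B$ or $A=\Oo(B)$ if $|A|\le CB$ for $h$ small enough, with $C$ independent of $h$, and $A\approx B$ if $A\lesssim B\lesssim A$. We set $U=(a,v)$, and $x=(x_1,y)$ with $y=(y_2,\dots,y_n)$. If $n=1$, the variable $y$ is absent.
\end{nota}

The singularity we consider is the one S.~Alinhac \cite{Al95,Al99} calls geometric blowup of cusp type.

\begin{defin}\label{def:cusp}
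The solution to \eqref{eq:euler} \emph{breaks generically} at $(t_*,x_*)$, $t_*>0$, if the following three conditions hold.
\begin{enumerate}\item On $[0,t_*]\times\R^n$, outside any neighborhood of $(t_*,x_*)$, $U$ coincides with an element of $(a_\infty,0)+C^\infty([0,t_*];H^\infty)$.
\item In suitable orthonormal coordinates centered at $x_*$, there are smooth functions $\Xi,W$ of $(t,\eta,y)$, defined near $m_*=(t_*,0,0)$, such that $\Xi$ and $\nabla_y\Xi$ vanish at $m_*$, and
\[
U\big(t,\Xi(t,\eta,y),y\big)=W(t,\eta,y)\quad\text{for }t\le t_*.
\]
\item We have $a(t_*,x_*)\ne0$ and, with $J=\p_\eta\Xi$,
\[
J=0,\quad\nabla_{\eta,y}J=0,\quad\p_tJ<0,\quad\nabla^2_{\eta,y}J>0,\quad\p_\eta W\neq0\quad\text{at }m_*.
\]
\end{enumerate}
\end{defin}

A star denotes the value at $(t_*,x_*)$. Give weight $1$ to $\eta$ and $y$, and weight $2$ to $t-t_*$. Let $O_k$ stand for a smooth function whose Taylor series at $m_*$ contains only monomials of weight at least $k$. After harmless normalizations (see \S\ref{sec:geom}), we have $a_*>0$ and
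\begin{equation}\label{eq:normal}
\Xi(t,\eta,y)=\sigma(t,y)+\big(t-t_*-q(y)\big)\eta-\frac\kappa6\eta^3+O_4,
\end{equation}
where $\kappa>0$, $q$ is a positive definite quadratic form, and $\sigma=\Xi_{|\eta=0}$. The front $x_1=\sigma(t,y)$ moves at the speed $v_{*,1}+c_*$ at the breaking point, where $c(\rho)=\sqrt{\rho f'(\rho)}$. Moreover, the constant
\[
\Gamma=\frac32+\frac{\rho_*f''(\rho_*)}{2f'(\rho_*)}
\]
is not zero. The relevant scale and variables are
\begin{equation}\label{eq:XT}
\mu=\Big(\frac{3h^2}{2c_*\kappa^2}\Big)^{1/7},\quad\xi=x_1-\sigma(t,y),\quad X=-\frac{\xi}{\kappa\mu^3},\quad T=\frac{t-t_*-q(y)}{\kappa\mu^2}.
\end{equation}

To define the universal profile, let $\sH(X,T)$ be the unique real root of $X=T\sH-\sH^3/6$ on the set $\mathcal C=\{T<|X|^{2/3}\}$, and let $D=(1+X^4+T^6)^{1/12}$.

\begin{prop}\label{prop:profile}
For each $T\in\R$, the equation
\begin{equation}\label{eq:PI2}
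X=T\sU-\frac16\sU^3-\frac1{24}\left(\sU_X^2+2\sU\sU_{XX}\right)-\frac1{240}\sU_{XXXX}
\end{equation}
has exactly one smooth real solution on $\R$ with $\p_X^j(\sU-\sH)=\Oo(|X|^{-2-j})$ at infinity for all $j\geq 0$. It is smooth in $(X,T)$, and solves
\begin{equation}\label{eq:kdv}
\sU_T+\sU\sU_X+\frac1{12}\sU_{XXX}=0.
\end{equation}
For all $K,i,j$, on the set where $T\le K$ and $D$ is large enough,
\begin{equation}\label{eq:UH}
\big|\p_T^i\p_X^j(\sU-\sH)\big|\le C_{K,i,j}\,D^{-6-2i-3j}.
\end{equation}
\end{prop}

Equation \eqref{eq:PI2} is the second member of the Painlev\'e~I hierarchy. The existence of its real pole-free solution is due to T.~Claeys and M.~Vanlessen \cite{CV}; see also \cite{Mo,Cl}. We give an independent proof because we need \eqref{eq:UH} in this uniform form. Our main result is the following.

\begin{theo}\label{theo:main}
Let $n\ge1$, and suppose that the solution to \eqref{eq:euler} breaks generically at $(t_*,x_*)$. Let $K>0$. For $h$ small enough, \eqref{eq:nls} has a unique solution such that $u^h-u^h_{|t=0}\in C([0,t_*+K\mu^2];H^\infty)$. In the region
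\begin{equation}\label{eq:window}
|t-t_*|\le K\mu^2,\quad|\xi|\le K\mu^3,\quad|y|\le K\mu,
\end{equation}
$u^h$ does not vanish, and $\rho^h=|u^h|^2$, $v^h=h\im(\nabla u^h/u^h)$ satisfy
\begin{equation}\label{eq:main}
\begin{pmatrix}\rho^h\\v^h\end{pmatrix}(t,x)=\begin{pmatrix}\rho\\v\end{pmatrix}\big(t_*,\sigma(t_*,y),y\big)-\frac\mu\Gamma\,\sU(X,T)\begin{pmatrix}\rho_*/c_*\\e_1\end{pmatrix}+\Oo\big(h^{4/7}\big).
\end{equation}
In the variables $(t,\xi,y)$, the remainder keeps the same size under any number of derivatives $\mu^2\p_t$, $\mu^3\p_\xi$, $\mu\p_y$.
\end{theo}

\begin{rema}
The existence of $u^h$ is part of the statement. The equation may be energy-supercritical, and such equations can blow up in finite time \cite{MRRS,BCGS}.
\end{rema}

\begin{rema}
As $T\to+\infty$, $\sU$ develops a modulated periodic wave \cite{GP,Cl}. Since $K$ is arbitrary, \eqref{eq:main} describes the birth of a dispersive shock, with as many oscillations as one wishes. We prove nothing about fixed times $t>t_*$.
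\end{rema}

\begin{ex}
Let $n=1$, $f(\rho)=\rho-1$, $a_\infty=1$, $a_0>0$ and $\phi_0'=2(a_0-1)$. The solution to \eqref{eq:euler} is a simple wave, constant along the lines $x=x_0+t(3a_0(x_0)-2)$. It breaks generically as soon as $a_0'$ attains its minimum at a single point, and this minimum is nondegenerate.
\end{ex}

\begin{ex}
Appendix~\ref{sec:examples} constructs data satisfying Definition~\ref{def:cusp} in every dimension, with $a_0,\phi_0\in C_c^\infty(\R^n)$ if one wishes. The word ``generic'' refers to the theory of shock formation, where cusp singularities are obtained, with finite smoothness, for open sets of data \cite{Al95,Al99,BSV}. We do not use that theory.
\end{ex}

In particular, the WKB approximation survives at the breaking time itself, and we can give the exact rates.

\begin{cor}\label{cor:rates}
Under the assumptions of Theorem~\ref{theo:main}, with norms in $L^\infty([0,t_*]\times\R^n)$,
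\[
\big\|u^h-ae^{i\phi/h}\big\|\approx h^{1/7}\quad;\quad\big\||u^h|^2-\rho\big\|\approx h^{2/7}\quad;\quad\big\|\nabla|u^h|^2\big\|\approx h^{-4/7}.
\]
\end{cor}

For one-dimensional systems, the conjecture is stated in \cite{DGKM} in terms of Riemann invariants, and it includes a finer prediction for the invariant which does not break. This holds as well.

\begin{prop}\label{prop:riemann}
Let $n=1$, $R_\pm(\rho,v)=v\pm\int_{\rho_*}^\rho c(s)\,ds/s$ and $R^h_\pm=R_\pm(\rho^h,v^h)$. Let $\beta_*$ be the time derivative at $t_*$ of $R_-(\rho,v)$ along the front. Under the assumptions of Theorem~\ref{theo:main}, in the region \eqref{eq:window},
\begin{align*}
R_+^h&=v_*-\frac{2\mu}{\Gamma}\,\sU(X,T)+\Oo\big(h^{4/7}\big),\\
R_-^h&=v_*+\beta_*(t-t_*)+\frac{\mu^2}{12c_*\Gamma}\,\sU_{XX}(X,T)+\Oo\big(h^{6/7}\big).
\end{align*}
\end{prop}

Let us situate these statements. The role of \eqref{eq:kdv} at wave breaking goes back to Gurevich and Pitaevskii \cite{GP}, and that of \eqref{eq:PI2} to formal work of Suleimanov and of Kudashev and Suleimanov \cite{KS}. Dubrovin's conjecture was extended to systems, including \eqref{eq:nls} with $n=1$, in \cite{DGKM}, and a two-dimensional version was proposed for Kadomtsev--Petviashvili equations in \cite{DGK16}. T.~Claeys and T.~Grava proved it for the Korteweg--de Vries equation and its hierarchy, with analytic data, by Riemann--Hilbert methods \cite{CG09,CG12}. The analogous question for the focusing cubic equation, where the profile is different, was settled in the same way in \cite{BT}. For non-integrable equations, expansions strictly before the breaking time are justified in \cite{Gr,MR}. We know of no earlier proof of universality for a non-integrable dispersive equation, or for $n\ge2$. The closest results in spirit concern viscous perturbations in dimension one \cite{Il,ChG,ACG}.

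We borrow three ideas: the change of unknown of E.~Grenier \cite{Gr}, the ghost weight of Alinhac \cite{Al01}, and the anisotropic scaling of point shocks used in \cite{BSV}.

Section~\ref{sec:wkb} sets up the equations and the geometry, and Section~\ref{sec:formal} explains the argument at a formal level. We prove Proposition~\ref{prop:profile} in Section~\ref{sec:profile}. Section~\ref{sec:approx} constructs an approximate solution, whose stability yields Theorem~\ref{theo:main} in Section~\ref{sec:stab}. The other two statements are deduced in Section~\ref{sec:cor}. Appendix~\ref{sec:examples} provides examples, and Appendix~\ref{sec:gkdv} treats generalized Korteweg--de Vries and Kawahara equations.

\section{WKB analysis near a breaking point}\label{sec:wkb}

\subsection{Grenier's system, with a gauge}

Let $P$ be a smooth real function of $(t,x)$, compactly supported in $x$, to be chosen later. Consider the system, for $\bu=(\alpha,\tv)\in\C\times\R^n\simeq\R^{n+2}$,
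\begin{equation}\label{eq:grenier}
\begin{aligned}
\p_t\alpha+\tv\cdot\nabla\alpha+\tfrac12\alpha\dive\tv&=i\big(\tfrac h2\Delta-P\big)\alpha\quad;\quad\alpha_{|t=0}=a_0,\\
\p_t\tv+\tv\cdot\nabla\tv+\nabla f(|\alpha|^2)&=h\nabla P\quad;\quad\tv_{|t=0}=\nabla\phi_0.
\end{aligned}
\end{equation}
The field $\tv$ remains curl-free. Thus $\tv=\nabla\varphi$, where
\begin{equation}\label{eq:phase}
\p_t\varphi+\tfrac12|\tv|^2+f(|\alpha|^2)=hP\quad;\quad\varphi_{|t=0}=\phi_0,
\end{equation}
and $u^h=\alpha e^{i\varphi/h}$ solves \eqref{eq:nls}, whatever $P$ is. Uniqueness in Theorem~\ref{theo:main} follows from the $L^2$ estimate for the difference of two bounded solutions.

With $I(\alpha,\tv)=(i\alpha,0)$, we write \eqref{eq:grenier} as
\begin{equation}\label{eq:system}
\cE(\bu):=\p_t\bu+\sum_{j=1}^nA_j(\bu)\p_{x_j}\bu=I\big(\tfrac h2\Delta-P\big)\bu+(0,h\nabla P),
\end{equation}
\[
A_j(\bu)(\dot\alpha,\dot\tv)=\Big(\tv_j\dot\alpha+\tfrac12\alpha\dot\tv_j,\ \tv_j\dot\tv+2f'(|\alpha|^2)\re(\bar\alpha\dot\alpha)e_j\Big).
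\]
Note that $\cE(U)=0$. Let $S(\bu)$ be the identity on $\C$, and multiplication by $1/(4f'(|\alpha|^2))$ on $\R^n$. Then $SA_j$ is symmetric, and $SI=I$ is skew-symmetric. By the energy method \cite{Ma,Gr}, \eqref{eq:system} has a local solution in $(a_\infty,0)+H^\infty$, which persists as long as one $H^k$ norm, $k>2+n/2$, stays bounded.

\subsection{Geometry of the singularity}\label{sec:geom}

Changing $u^h$ into $-u^h$ if necessary, we have $a_*>0$. Replacing $\eta$ by a suitable linear combination of $\eta$ and $y$, we get
\[
J=t-t_*-q(y)-\tfrac\kappa2\eta^2+O_3,
\]
hence \eqref{eq:normal}. With $F=\Xi-\sigma$, we have
\begin{equation}\label{eq:F}
J=F_\eta=O_2,\quad F_t=\eta+O_2,\quad\nabla_yF=O_2.
\end{equation}
We shrink the domain of $\Xi$ and extend $\sigma$ to a function in $C_c^\infty(\R\times\R^{n-1})$. Then $(t,\xi,y)$ are global coordinates, $dx=d\xi\,dy$, and
\[
\cE(\bu)=\p_t\bu+\cA\,\p_\xi\bu+\sum_{j\ge2}A_j\p_{y_j}\bu,\qquad\cA(t,y,\bu)=A_1-\sigma_t-\sum_{j\ge2}\sigma_{y_j}A_j.
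\]
Unless otherwise stated, $\p_t$ and $\p_y$ are now taken at fixed $\xi$, or at fixed $\eta$ for functions of $(t,\eta,y)$. The symbols $\nabla$ and $\Delta$ still refer to $x$. Set
\[
Y=W_t+\sum_{j\ge2}A_j(W)W_{y_j},\qquad E=JY+\Big(\cA(t,y,W)-F_t-\sum_{j\ge2}F_{y_j}A_j(W)\Big)W_\eta.
\]
For an \emph{arbitrary} function $\eta(t,\xi,y)$, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{aligned}
\cE\big(W(t,\eta,y)\big)={}&(1-J\eta_\xi)Y+(\eta_t+F_t\eta_\xi)W_\eta\\
&+\sum_{j\ge2}(\eta_{y_j}+F_{y_j}\eta_\xi)A_j(W)W_\eta+\eta_\xi E.
\end{aligned}
\end{equation}
If $\eta$ solves $F(t,\eta,y)=\xi$, the three brackets vanish. Therefore $E=0$ for $t\le t_*$.

Let $r=W_\eta(m_*)$, and let $\cA_*$ be the value of $\cA$ at the breaking point. The relation $E(m_*)=0$ reads $\cA_*r=0$. Since $v$ is a gradient and $\nabla_y\Xi(m_*)=0$, the vector $r$ lies in the plane $\R\times\R e_1$. There, $A_1(U_*)$ has the eigenvectors $(\pm a_*/(2c_*),e_1)$, with eigenvalues $v_{*,1}\pm c_*$. Changing $(x_1,\eta)$ into $(-x_1,-\eta)$ if necessary, $r$ corresponds to the sign $+$. The eigenvalues of $\cA_*$ on $\R^{n+2}$ are then $0$, which is simple, $-c_*$ and $-2c_*$. Hence
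\begin{equation}\label{eq:sign}
S_*\cA_*\le0,\qquad\ker S_*\cA_*=\R r,\qquad\text{where }S_*=S(U_*).
\end{equation}
Let $A'[z]$ be the derivative of $A_1$ at $U_*$ in the direction $z$. The scalar product of $\p_\eta E(m_*)=0$ with $S_*r$ gives
\begin{equation}\label{eq:GNL}
\langle S_*A'[r]r,r\rangle=\langle S_*r,r\rangle.
\end{equation}
In other words, the derivative of the eigenvalue $v_1+c$ along $r$ is $1$. Its derivative along $(a_*/(2c_*),e_1)$ is $\Gamma$. So $\Gamma\ne0$, and
\[
r=\frac1\Gamma\Big(\frac{a_*}{2c_*},\,e_1\Big).
\]

\section{Wave breaking: formal computations}\label{sec:formal}

This section only serves as a guide. At time $t_*-\tau$, the Euler solution has a steep part of amplitude $\tau^{1/2}$, of width $\tau^{3/2}$ in $\xi$ and $\tau^{1/2}$ in $y$. Sound waves of wave number $k$ for \eqref{eq:nls} have frequency $c_*k+h^2k^3/(8c_*)+\cdots$. As in the long wave regime \cite{CR10}, we therefore expect the amplitude along $r$ to solve
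\begin{equation}\label{eq:kdvh}
\eta_t+\eta\eta_\xi=\frac{h^2}{8c_*}\eta_{\xi\xi\xi},
\end{equation}
with $y$ as a parameter. The right-hand side has relative size $h^2\tau^{-7/2}$, whence the scales \eqref{eq:XT}.

Once \eqref{eq:kdvh} is taken into account, the neglected terms create an error of size $h^2\tau^{-5/2}$ in $L^\infty$, or $h^2\tau^{-7/4}$ in $L^2(d\xi)$. On the other hand, $|\eta_\xi|\le1/\tau$ at leading order, so the linearization of \eqref{eq:kdvh} amplifies $L^2$ norms at most like $\tau^{-1/2}$. Since $1/2<7/4$, early errors are dominated by late ones, and an energy estimate should suffice.

There are three obstacles.
\begin{itemize}
\item The usual estimate for the system gives $\tau^{-C}$, with no control on $C$. We recover the scalar exponent with a weight, which exploits the fact that all the other waves cross the front transversally.
\item This weight is incompatible with $h\Delta$, since frequencies beyond $1/h$ overtake the front. We first remove the dispersion above an intermediate frequency, between $\mu^{-3}$ and $1/h$. The resulting solution solves the true system up to $\Oo(h^\infty)$, and a loss $\tau^{-C}$ is then harmless.
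\item Passing from $L^2(dy)$ to $L^\infty(dy)$ costs $\tau^{-(n-1)/4}$. This is avoided by localizing in $y$: in the remaining time, signals travel a distance $\tau\ll\tau^{1/2}$.
\end{itemize}

\section{Proof of Proposition~\ref{prop:profile}}\label{sec:profile}

\subsection{Formal solution}

For a function $V(X,T)$, set
\begin{align*}
\cK[V]&=V_T+VV_X+\tfrac1{12}V_{XXX},\\
\cG[V]&=X-TV+\tfrac16V^3+\tfrac1{24}(V_X^2+2VV_{XX})+\tfrac1{240}V_{XXXX}.
\end{align*}
With $\cG'$ the linearization of $\cG$, we have the classical identity
\begin{equation}\label{eq:compat}
\big(\p_T+V\p_X+\tfrac1{12}\p_X^3\big)\cG[V]=\cG'[V]\,\cK[V].
\end{equation}
It is immediate for the part $X-TV$. For the rest, it expresses that \eqref{eq:kdv} commutes with the next flow of its hierarchy.

Give degrees $3$ and $2$ to $X$ and $T$. On $\mathcal C$, the function $\sH$ is smooth and homogeneous of degree $1$, with $\frac12\sH^2-T>0$ and
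\begin{equation}\label{eq:H}
\sH_X=-\big(\tfrac12\sH^2-T\big)^{-1},\qquad\sH_T+\sH\sH_X=0.
\end{equation}
The equation $\cG=0$ has a unique formal solution $\sH+\sum_{k\ge1}\sH_k$ with $\sH_k$ homogeneous of degree $1-7k$: each step is a division by $\frac12\sH^2-T$. This series also solves $\cK=0$. Indeed, by \eqref{eq:compat}, the product of $\frac12\sH^2-T$ with the term of highest degree in $\cK$ must vanish.

Fix $K>0$. Borel's lemma gives a smooth real function $\sV$ on $\{T\le K\}$, asymptotic to this series as $D\to\infty$, with all derivatives. Then $\cG[\sV]$, $\cK[\sV]$ and their derivatives are $\Oo(D^{-\infty})$.

\subsection{Integration from $T=-\infty$}

We seek $\sU=\sV+w$, with
\begin{equation}\label{eq:wkdv}
w_T+(\sV w)_X+ww_X+\tfrac1{12}w_{XXX}=-\cK[\sV].
\end{equation}
Let $\Theta=K+1-T$ and $\varpi=\langle\Theta^{-3/2}X\rangle$. We have $|\p_X^j\sV|\le C_j/\Theta$ for $j\ge1$, and $|(\p_T+\sV\p_X)\varpi|\le C\varpi/\Theta$. Set $M_{k,m}=\sum_{j\le m}\|\varpi^k\p_X^jw\|_{L^2}$. Integrations by parts give
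\begin{align*}
\tfrac{d}{dT}M_{0,m}&\le C_m\big(\Theta^{-1}+\|w_X\|_{L^\infty}\big)M_{0,m}+\Oo(\Theta^{-\infty}),\\
\tfrac{d}{dT}M_{k,m}&\le C_{k,m}\big(\Theta^{-1}+M_{0,m+2}\big)M_{k,m}+C_{k,m}M_{k-1,m+2}+\Oo(\Theta^{-\infty}),\quad k\ge1.
\end{align*}
On a bounded time interval, these bounds are uniform when the coefficient $\sV$ is cut off for very large $|X|$. Hence \eqref{eq:wkdv} is locally well-posed in the Schwartz class, in both time directions, and solutions persist while $\|w\|_{H^2}$ is bounded.

Solve \eqref{eq:wkdv} with $w(T_0)=0$. While $M_{0,2}\le1/\Theta$, the Gronwall factors are powers of $\Theta$, whereas the sources are $\Oo(\Theta^{-\infty})$. A continuity argument, followed by an induction on $k$, gives $T_1<0$ such that $M_{k,m}=\Oo(\Theta^{-\infty})$ on $[T_0,T_1]$, uniformly in $T_0$. Letting $T_0\to-\infty$ along a sequence, we obtain a solution on $(-\infty,T_1]$ which is $\Oo(D^{-\infty})$ with all derivatives. We extend it to a maximal solution.

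By \eqref{eq:compat}, $\frac{d}{dT}\|\cG[\sU]\|_{L^2}^2=\int\sU_X\,\cG[\sU]^2$. As $T\to-\infty$, we have $\sU_X=\Oo(1/\Theta)$ and $\|\cG[\sU]\|_{L^2}=\Oo(\Theta^{-\infty})$. Therefore $\cG[\sU]=0$.

\subsection{Absence of poles}

By \eqref{eq:wkdv}, $\|w\|_{L^2}$ is bounded on bounded time intervals. Multiply $\cG[\sV+w]-\cG[\sV]=-\cG[\sV]$ by $w$ and integrate:
\begin{equation}\label{eq:coercive}
\begin{aligned}
&\int\Big(\frac{w_{XX}^2}{240}+\frac{\sV ww_{XX}}{12}+\frac{\sV^2w^2}2\Big)+\int\Big(\frac{\sV_{XX}}{24}-T\Big)w^2\\
&\qquad+\int\Big(\frac{\sV w}2+\frac{w_{XX}}{16}\Big)w^2+\int\frac{w^4}6=-\int\cG[\sV]w.
\end{aligned}
\end{equation}
The first integrand is a positive definite form in $(w_{XX},\sV w)$, because $1/144<1/120$. Since $\|w\|_{L^4}^4\le C\|w\|_{L^2}^{7/2}\|w_{XX}\|_{L^2}^{1/2}$, Young's inequality bounds $\|w_{XX}\|_{L^2}$ in terms of $\|w\|_{L^2}$. Thus $w$ exists up to $T=K$, and \eqref{eq:UH} follows.

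\subsection{Uniqueness}

Let $\sU+w$ be another solution to \eqref{eq:PI2} at a time $T_0\le K$, with the stated behavior at infinity. If $\p_X^jw=\Oo(|X|^{-k-j})$ for all $j$, the difference of the two equations improves $k$ to $k+7/3$. So $w$ is a Schwartz function.

Solve \eqref{eq:wkdv} backward from $T_0$, with $\sV$ replaced by $\sU$. By \eqref{eq:compat}, the relation $\cG[\sU+w]=0$ persists, so the solution is global as above. For $T$ very negative, $\sU_X<0$, hence $\frac d{dT}\|w\|_{L^2}^2=-\int\sU_Xw^2\ge0$. Thus $\|w\|_{L^2}$ stays bounded as $T\to-\infty$. Now \eqref{eq:coercive} gives
\[
(|T|-C)\|w\|_{L^2}^2\le C\|w\|_{L^2}^{14/3},
\]
so $w$ vanishes for $T$ very negative, hence for all $T$. In particular, $\sU$ does not depend on $K$.\qed

\section{An approximate solution}\label{sec:approx}

Fix $K>0$. From now on $0\le t\le t_*+K\mu^2$, and constants may depend on $K$ and on the number of derivatives. Recall that $h^2\approx\mu^7$.

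\subsection{Symbols}

Let $\mathcal N$ be a small neighborhood of $(t_*,x_*)$, independent of $h$. Set
\[
d_0=\big((t-t_*)^6+\xi^4+|y|^{12}\big)^{1/12},\qquad d=\big(d_0^{12}+\mu^{12}\big)^{1/12},
\]
\[
\p^\gamma=\p_t^{\gamma_0}\p_\xi^{\gamma_1}\p_y^{\gamma'},\qquad[\gamma]=2\gamma_0+3\gamma_1+|\gamma'|.
\]
An $h$-dependent function on $\mathcal N$, or on part of it, belongs to $\Sigma^k$ if its derivatives $\p^\gamma$ are $\Oo(d^{k-[\gamma]})$ for all $\gamma$. We use the following elementary rules.
\begin{itemize}
\item $\Sigma^k\Sigma^l\subset\Sigma^{k+l}$ and $h^2\Sigma^{k-7}\subset\Sigma^k$. Where $d\lesssim\mu$, the last inclusion is an equality.
\item If $\eta\in\Sigma^1$, a function $O_k$ evaluated at $(t,\eta,y)$ is in $\Sigma^k$. Changing $\eta$ by an element of $h^2\Sigma^{-6}$ changes it by an element of $h^2\Sigma^{k-7}$.
\end{itemize}
Define $\eta^\sU=-\mu\sU(X,T)$ and $\eta^\sH=-\mu\sH(X,T)$. The first function solves \eqref{eq:kdvh}. The second is independent of $h$, solves $\eta_t+\eta\eta_\xi=0$, and is the root of $\xi=(t-t_*-q(y))\eta-\kappa\eta^3/6$.

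\begin{lem}\label{lem:root}
There is $\varepsilon_0>0$ such that, on the set $\{0<d_0\le\varepsilon_0,\ t-t_*\le\varepsilon_0d_0^2\}$, the equation $F(t,\eta,y)=\xi$ has a smooth solution $\eta^0$, with $\p^\gamma(\eta^0-\eta^\sH)=\Oo(d_0^{2-[\gamma]})$. For $t\le t_*$, $U=W(t,\eta^0,y)$.
\end{lem}

\begin{proof}
On the compact set $\{d_0=1,\ t\le t_*\}$, we have $(X,T)\in\mathcal C$, so $\eta^\sH$ is a simple root. This remains true for $t-t_*\le\varepsilon_0$. Rescale $(t-t_*,\xi,y,\eta)$ by $(\lambda^2,\lambda^3,\lambda,\lambda)$. By \eqref{eq:normal}, the equation $F=\xi$ becomes the cubic equation plus $\lambda$ times a smooth function, and the implicit function theorem applies. For $t\le t_*$, $F$ is strictly monotone in $\eta$, which gives the last claim.
\end{proof}

Since $q$ is positive definite and $t-t_*\le K\mu^2$, we have $\mu D\approx d$. So $\eta^\sU\in\Sigma^1$ by Proposition~\ref{prop:profile}. Fix $R$ large. On $\{d\ge R\mu\}$, Lemma~\ref{lem:root} and \eqref{eq:UH} give
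\begin{equation}\label{eq:e}
\eta^0-\eta^\sH\in\Sigma^2,\qquad e:=\eta^\sU-\eta^\sH\in h^2\Sigma^{-6}.
\end{equation}
Let $\theta$ be smooth, equal to $0$ on $[0,R]$ and to $1$ on $[2R,\infty)$. We regularize $\eta^0$ by
\[
\eta^h=\eta^\sU+\theta(d/\mu)\big(\eta^0-\eta^\sH\big).
\]
Then $\eta^h-\eta^\sU\in\Sigma^2$ on $\mathcal N$, and $\eta^h=\eta^0+e$ where $d\ge2R\mu$.

\subsection{The local ansatz}

Set
\[
U^{\rm loc}=(a^{\rm loc},v^{\rm loc})=W(t,\eta^h,y)+h^2\eta^h_{\xi\xi}\,r',\qquad r'=\frac1{16c_*^2\Gamma}\Big(\frac{a_*}{2c_*},-e_1\Big).
\]
We have
\begin{equation}\label{eq:Uloc}
U^{\rm loc}-W(t_*,0,y)-\eta^\sU r\in\Sigma^2.
\end{equation}

\begin{lem}\label{lem:local}
We have $\cE(U^{\rm loc})-\big(0,\frac{h^2}2\nabla(\Delta a^{\rm loc}/a^{\rm loc})\big)\in h^2\Sigma^{-7}$.
\end{lem}

\begin{proof}
Write $\equiv$ for equality modulo $h^2\Sigma^{-7}$. We first claim that for $\eta=\eta^h$,
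\begin{equation}\label{eq:brackets}
1-J\eta_\xi\equiv0,\qquad\eta_{y_j}+F_{y_j}\eta_\xi\equiv0,\qquad\eta_t+F_t\eta_\xi\equiv\frac{h^2}{8c_*}\eta^\sU_{\xi\xi\xi}.
\end{equation}
Where $d\le3R\mu$, we compute modulo $\Sigma^0$. The claim then follows from \eqref{eq:F}, \eqref{eq:kdvh} and $\eta^h-\eta^\sU\in\Sigma^2$.

Where $d\ge2R\mu$, the three left-hand sides vanish for $\eta=\eta^0$, and we add $e$. By \eqref{eq:F} and \eqref{eq:e}, the first two change by elements of $h^2\Sigma^{-7}$, and so does $(F_t-\eta)\eta_\xi$. The change in $\eta_t+\eta\eta_\xi$ is
\[
e_t+\p_\xi\big(\eta^0e+\tfrac12e^2\big)\equiv e_t+\p_\xi\big(\eta^\sH e+\tfrac12e^2\big)=\frac{h^2}{8c_*}\eta^\sU_{\xi\xi\xi}.
\]
This proves \eqref{eq:brackets}. Since $E$ is smooth and vanishes for $t\le t_*$, it is $\Oo(h^\infty)$ with all derivatives. So \eqref{eq:chain} gives $\cE(W(t,\eta^h,y))\equiv h^2\eta^\sU_{\xi\xi\xi}\,r/(8c_*)$. The corrector belongs to $h^2\Sigma^{-5}$, and contributes only through $\cA_*\p_\xi$. As $\cA_*r'=-2c_*r'$,
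\[
\cE(U^{\rm loc})\equiv h^2\eta^\sU_{\xi\xi\xi}\Big(\frac r{8c_*}-2c_*r'\Big)=h^2\eta^\sU_{\xi\xi\xi}\Big(0,\frac{e_1}{4c_*\Gamma}\Big).
\]
Finally, $\nabla=(1,-\nabla_y\sigma)\p_\xi+(0,\nabla_y)$ and $\nabla_y\sigma=O_1$. By \eqref{eq:Uloc}, we infer $\frac{h^2}2\nabla(\Delta a^{\rm loc}/a^{\rm loc})\equiv h^2\eta^\sU_{\xi\xi\xi}\,e_1/(4c_*\Gamma)$.
\end{proof}

\subsection{The global ansatz and the choice of gauge}

Let $\chi\in C_c^\infty(\mathcal N;[0,1])$ be equal to $1$ on a neighborhood $\mathcal N'$ of $(t_*,x_*)$. By Definition~\ref{def:cusp}, there is $\widetilde U=(\widetilde a,\widetilde v)$ in $(a_\infty,0)+C^\infty([0,t_*+1];H^\infty)$ which equals $U$ for $t\le t_*$, outside a compact subset of $\mathcal N'$. In Cartesian coordinates, denote $\mathcal T_v=\p_t+v\cdot\nabla+\frac12\dive v$, and solve
\[
\mathcal T_{\widetilde v}\,\widetilde b=\tfrac12\Delta\widetilde a\quad;\quad\widetilde b_{|t=0}=0.
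\]
Define
\[
(a^\sharp,v^\sharp)=\chi U^{\rm loc}+(1-\chi)\widetilde U,\qquad b=(1-\chi)\widetilde b,\qquad\bu^\sharp=(a^\sharp+ihb,v^\sharp),
\]
\[
P=\frac h{a^\sharp}\Big(\frac12\Delta a^\sharp-\mathcal T_{v^\sharp}b\Big).
\]
The last bracket is supported in $\operatorname{supp}\chi$, where $a^\sharp\ge a_*/2$. So $P$ is well defined, even in the presence of vacuum.

The function $\bu^\sharp$ has the initial data of \eqref{eq:grenier}. Let $\cR$ be the error it leaves in \eqref{eq:system}. By the choice of $P$, the imaginary part of its first component vanishes:
\[
\cR=\cE(a^\sharp,v^\sharp)+\Big(\tfrac{h^2}2\Delta b-hPb,\ \nabla\big(f((a^\sharp)^2+h^2b^2)-f((a^\sharp)^2)\big)-h\nabla P\Big).
\]
On $\mathcal N'$, we have $b=0$ and $\bu^\sharp=U^{\rm loc}$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:inner}
P\in h\Sigma^{-5},\qquad\cR\in h^2\Sigma^{-7}\quad\text{on }\mathcal N'.
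\end{equation}
On $\mathcal N\setminus\mathcal N'$, $U^{\rm loc}-\widetilde U=\Oo(h^2)$ with all derivatives. Therefore, outside $\mathcal N'$, the functions $\bu^\sharp-(a_\infty,0)$, $P/h$, $\cR/h^2$ and all their derivatives are bounded in $L^\infty_t(L^2_x\cap L^\infty_x)$.

\section{Proof of Theorem~\ref{theo:main}}\label{sec:stab}

Let
\[
\tau=\tau(t)=t_*-t+(K+1)\mu^2,\quad\text{so that }\mu^2\le\tau\lesssim\min(1,d^2).
\]

\begin{prop}\label{prop:stab}
For $h$ small, the solution to \eqref{eq:grenier} exists on $[0,t_*+K\mu^2]$, and for every $\gamma$,
\begin{equation}\label{eq:stab}
\big\|\p^\gamma(\bu-\bu^\sharp)(t)\big\|_{L^\infty}\lesssim\mu^6\tau^{-2-[\gamma]/2}.
\end{equation}
\end{prop}

Theorem~\ref{theo:main} follows at once. In the region \eqref{eq:window}, $\tau\approx d^2\approx\mu^2$, so $\bu-\bu^\sharp\in\Sigma^2$. Since $b=0$ there, we also have $v^h-\tv=h\im(\nabla\alpha/\alpha)\in h\Sigma^{-1}\subset\Sigma^2$. Then \eqref{eq:Uloc} yields \eqref{eq:main}.

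To prove the proposition, set $p=\chi\,\p_\xi\eta^\sU$. From Section~\ref{sec:approx}, we retain
\begin{equation}\label{eq:coeff}
\p^\beta\bu^\sharp=\Oo\big(\tau^{(1-[\beta])/2}\big)\ \ (\beta\ne0),\qquad\p^\beta P=\Oo\big(\mu^{1/2}\tau^{-1-[\beta]/2}\big),
\end{equation}
\begin{equation}\label{eq:slope}
\p_\xi\bu^\sharp=p\,r+\Oo(\tau^{-1/2}),\qquad|p|\lesssim\chi d^{-2},\qquad|p|\le\frac1\tau+\frac{C\mu^2}{\tau^2}.
\end{equation}
The constant $1$ in the last bound is essential. It comes from $|\sU_X|\le|T|^{-1}+C|T|^{-9/2}$ for $T$ very negative, a consequence of \eqref{eq:H} and \eqref{eq:UH}.

\subsection{Truncation of the dispersion}

Let $\ell=h^{13/14}$, so that $h/\ell$ and $\ell/\mu^3$ are both of order $h^{1/14}$. Let $\vartheta\in C_c^\infty(\R^n)$ be real, even, and equal to $1$ near $0$. Set
\[
\cD=\tfrac h2\,I\Delta\,\vartheta(-i\ell\nabla).
\]
Let $\widetilde\bu$ solve \eqref{eq:system}, with the same data, but with $\frac h2I\Delta$ replaced by $\cD$. This is a symmetrizable hyperbolic system perturbed by a bounded operator, so $\widetilde\bu$ persists as long as its Lipschitz norm is bounded \cite{Ma}.

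Each spatial derivative of $\bu^\sharp$ costs at most $\mu^{-3}$. Hence the truncation changes $\cR$ by $\Oo(h^\infty)$ in $H^\infty$, with all time derivatives, and we keep the notation $\cR$. Let $w=\widetilde\bu-\bu^\sharp$. At $t=0$, we have $w=0$, and $\p^\gamma w=\Oo(h^2)$ in $H^\infty$ by the equation.

For $\mu\le L<1$, we use the weights $\psi(y)=L^{1-n}\langle(y-y_0)/L\rangle^{-n}$, $y_0\in\R^{n-1}$. For $L=1$, we use $\psi=1$. At a given time, define
\begin{align*}
\|w\|_{k,L}&=\sup_{y_0}\sum_{|\gamma|\le k}\tau^{[\gamma]/2}\|\p^\gamma w\|_{L^2(\psi\,d\xi dy)},\\
\|w\|_{k,0}&=\sup_y\sum_{|\gamma|\le k}\tau^{[\gamma]/2}\|\p^\gamma w(t,\cdot,y)\|_{L^2(d\xi)}.
\end{align*}
For $L<1$, $\|w\|_{k,L}\lesssim\|w\|_{k,0}$. Sobolev's inequality, on balls of radius $\tau^{1/2}$ in $y$ and on intervals of length $\tau^{3/2}$ in $\xi$, gives
\begin{equation}\label{eq:sobolev}
\begin{aligned}
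\|w\|_{k-n,0}&\lesssim\big(1+L\tau^{-1/2}\big)^{(n-1)/2}\|w\|_{k,L},\\
\tau^{[\gamma]/2}\|\p^\gamma w\|_{L^\infty}&\lesssim\tau^{-3/4}\|w\|_{|\gamma|+1,0}.
\end{aligned}
\end{equation}
Since $\int d^{-14}\,d\xi\lesssim\tau^{-11/2}$, \eqref{eq:inner} yields, for all $k$ and $L$,
\begin{equation}\label{eq:Rnorm}
\|\cR\|_{k,L}\lesssim h^2\tau^{-11/4}.
\end{equation}

\begin{lem}\label{lem:comm}
Suppose $\tau\lesssim L$. Let $\omega=\omega_1\psi$, with $\omega_1\approx1$ and $\nabla\omega_1=\Oo(1/\tau)$. Then
\begin{align*}
\Big|\int\omega\langle\cD z,z\rangle\Big|&\lesssim\frac{h^{1/14}}\tau\|z\|^2_{L^2(\psi)},\\
\tau^{[\gamma]/2}\big\|[\p^\gamma,\cD]w\big\|_{L^2(\psi)}&\lesssim\frac{h^{1/14}}\tau\sum_{|\beta|\le|\gamma|}\tau^{[\beta]/2}\|\p^\beta w\|_{L^2(\psi)}.
\end{align*}
\end{lem}

\begin{proof}
We have $\cD z(x)=h\ell^{-2}\int\mathsf k(x')Iz(x-\ell x')\,dx'$, where $\mathsf k$ is a real, even Schwartz function. A translation by $\ell x'$ changes $\psi$ by a factor $\Oo(\langle x'\rangle^n)$. By skew-symmetry,
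\[
2\int\omega\langle\cD z,z\rangle=\frac h{\ell^2}\iint\mathsf k(x')\big(\omega(x)-\omega(x-\ell x')\big)\langle Iz(x-\ell x'),z(x)\rangle\,dx\,dx'.
\]
The difference of the weights is $\Oo(\ell\tau^{-1}\langle x'\rangle^{n+1}\psi)$, whence the first bound.

In our coordinates, the translation reads $(\xi,y)\mapsto(\xi+\ell\varsigma,y-\ell y')$, where
\[
\varsigma=-x_1'+\big(\sigma(t,y)-\sigma(t,y-\ell y')\big)/\ell.
\]
All derivatives of $\varsigma$ in $(t,y)$ are $\Oo(|x'|)$. In each term of the commutator, $j\ge1$ derivatives in $(t,y)$ are thus replaced by $\ell\p_\xi$, and some others may be lost on $\varsigma$. The term involves $\ell^j\p^\beta w$, with $|\beta|\le|\gamma|$ and $[\beta]\le[\gamma]+2j$. It contributes a factor $h\ell^{-2}(\ell/\tau)^j\lesssim h^{1/14}/\tau$.
\end{proof}

\subsection{The energy estimate}

Fix a large even integer $m$. We work on the maximal interval $[0,t^\dagger]\subset[0,t_*+K\mu^2]$ on which
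\begin{equation}\label{eq:boot}
\|\p^\gamma w\|_{L^\infty}\le\mu^{1/2}\tau^{(1-[\gamma])/2}\quad\text{for }|\gamma|\le\tfrac m2+1.
\end{equation}

\begin{lem}\label{lem:energy}
Let $k\le m$ and $0\le t_1\le t\le t^\dagger$. If $L<1$, assume $\tau(t_1)\le L$. Then
\[
\|w(t)\|_{k,L}\lesssim\frac{\tau(t_1)}{\tau(t)}\|w(t_1)\|_{k,L}+h^2\tau(t)^{-7/4}.
\]
\end{lem}

\begin{proof}
The function
\[
g=\tau^{-1/2}+L^{-1}+h^{1/14}\tau^{-1}+\mu^2\tau^{-2}
\]
has a bounded integral over $[t_1,t]$. Fix a weight $\psi$. For a constant $\Lambda$ chosen below, set
\[
\omega=e^{\Lambda\zeta}\psi,\qquad\zeta=\chi\,\xi d^{-2},\qquad N_\gamma^2=\tau^{[\gamma]}\int\omega\,\langle S(\widetilde\bu)\p^\gamma w,\p^\gamma w\rangle.
\]
Since $\xi d^{-2}\in\Sigma^1$, $\zeta$ is bounded and $\p_{t,y}\zeta=\Oo(\tau^{-1/2})$. Moreover,
\begin{equation}\label{eq:ghost}
\p_\xi\zeta=\zeta_1+\Oo(1),\qquad\zeta_1=\chi d^{-2}\Big(1-\frac{2\xi^4}{3d^{12}}\Big)\ge\frac13\chi d^{-2}.
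\end{equation}
Write $\beta\prec\gamma$ if $2|\beta|-\beta_1<2|\gamma|-\gamma_1$. In sums, multi-indices have length at most $k$.

\emph{Step 1: commutators.} We claim that $z=\p^\gamma w$ solves
\begin{equation}\label{eq:z}
\p_tz+\cA(\widetilde\bu)\p_\xi z+\sum_{j\ge2}A_j(\widetilde\bu)\p_{y_j}z+p\big(\gamma_1A'[r]z+A'[z]r\big)=\cD z+Z_\gamma,
\end{equation}
\begin{equation}\label{eq:Z}
\tau^{[\gamma]/2}\|Z_\gamma\|_{L^2(\psi)}\lesssim\frac1\tau\sum_{\beta\prec\gamma}N_\beta+g\sum_\beta N_\beta+\|\cR\|_{k,L}.
\end{equation}
To see this, subtract the equations for $\widetilde\bu$ and $\bu^\sharp$, and apply $\p^\gamma$. We list the terms which arise besides $\p^\gamma\cR$, measured in $\tau^{[\gamma]/2}\|\cdot\|_{L^2(\psi)}$.

(a) Terms at least quadratic in $w$. All the factors $\p^\beta w$ but one have $|\beta|\le m/2+1$, and are estimated by \eqref{eq:boot}. This gains $\mu^{1/2}\tau^{1/2}$, while the derivative present in the equation costs at most $\tau^{-3/2}$. These terms are $\Oo(\mu^{1/2}\tau^{-1}\sum N_\beta)$.

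(b) The terms $\p^\gamma(PIw)$ and $[\p^\gamma,\cD]w$. They are $\Oo(g\sum N_\beta)$, by \eqref{eq:coeff} and Lemma~\ref{lem:comm}.

(c) The terms $\p^\beta(A_j(\bu^\sharp))\,\p_{y_j}\p^{\gamma-\beta}w$, $\beta\ne0$. They are $\Oo(\sum N_\beta)$, by \eqref{eq:coeff}.

(d) The terms $\p^\beta(\cA(\bu^\sharp))\,\p_\xi\p^{\gamma-\beta}w$, $\beta\ne0$. They are $\Oo(\tau^{-1}N_\delta)$, where $\p^\delta=\p_\xi\p^{\gamma-\beta}$. We have $\delta\prec\gamma$, except when $\p^\beta=\p_\xi$. That case gives $\gamma_1\p_\xi(\cA(\bu^\sharp))z$.

(e) The term $\p^\gamma(Bw)$, where $Bw$ is the part of
\[
\big(\cA(\widetilde\bu)-\cA(\bu^\sharp)\big)\p_\xi\bu^\sharp+\sum_{j\ge2}\big(A_j(\widetilde\bu)-A_j(\bu^\sharp)\big)\p_{y_j}\bu^\sharp
\]
which is linear in $w$. As $\p^\beta B=\Oo(\tau^{-1-[\beta]/2})$, it equals $Bz$ up to $\Oo(\tau^{-1}\sum_{\beta\prec\gamma}N_\beta)$.

In the two terms left over from (d) and (e), we use \eqref{eq:slope} and freeze the matrices at the breaking point. On the support of $\chi$, they differ from their frozen values by $\Oo(d)$, and $|p|\,d\lesssim\tau^{-1/2}$. The claim follows.

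\emph{Step 2: the weight.} Take the scalar product of \eqref{eq:z} with $2\omega S(\widetilde\bu)z$, and integrate by parts. By \eqref{eq:coeff}, \eqref{eq:slope} and \eqref{eq:boot}, $\p_{t,y}\widetilde\bu=\Oo(g)$ and $\p_\xi\widetilde\bu=pr+\Oo(g)$. Also $\nabla\psi=\Oo(\psi/L)$ and $S\cD=\cD$. Using Lemma~\ref{lem:comm}, and freezing the matrices again, we get
\[
\frac d{dt}\int\omega\langle Sz,z\rangle=\int\omega\Big(p\langle M_\gamma z,z\rangle+\Lambda\zeta_1\langle S_*\cA_*z,z\rangle+\Oo(g|z|^2)+2\langle SZ_\gamma,z\rangle\Big).
\]
Here, with $S'$ the differential of $S$ at $U_*$, $M_\gamma$ is the constant matrix
\[
M_\gamma z=S'[r]\cA_*z+(1-2\gamma_1)S_*A'[r]z-2S_*A'[z]r.
\]
By \eqref{eq:GNL}, $\langle M_\gamma r,r\rangle=-(1+2\gamma_1)\langle S_*r,r\rangle$. Decompose $z$ along $r$ and its $S_*$-orthogonal complement. In view of \eqref{eq:sign}, there is $C_m$ such that
\[
|\langle M_\gamma z,z\rangle|\le\big(\tfrac32+2\gamma_1\big)\langle S_*z,z\rangle-C_m\langle S_*\cA_*z,z\rangle.
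\]
By \eqref{eq:slope} and \eqref{eq:ghost}, we can fix $\Lambda$, independent of $h$, such that $\Lambda\zeta_1\ge C_m|p|$. The last bound in \eqref{eq:slope} then gives
\[
p\langle M_\gamma z,z\rangle+\Lambda\zeta_1\langle S_*\cA_*z,z\rangle\le\frac{3/2+2\gamma_1}\tau\langle S(\widetilde\bu)z,z\rangle+\Oo(g|z|^2).
\]

\emph{Step 3: summation.} Since $\dot\tau=-1$ and $[\gamma]/2\ge\gamma_1$, we have proved
\[
\dot N_\gamma\le\frac3{4\tau}N_\gamma+\frac C\tau\sum_{\beta\prec\gamma}N_\beta+Cg\sum_\beta N_\beta+C\|\cR\|_{k,L}.
\]
The singular part of this system is triangular. For a fixed small $\varepsilon>0$, the sum $N=\sum_\gamma\varepsilon^{2|\gamma|-\gamma_1}N_\gamma$ satisfies
\[
\dot N\le\big(\tau^{-1}+Cg\big)N+C\|\cR\|_{k,L}.
\]
Apply Gronwall's inequality to $\tau N$, use \eqref{eq:Rnorm}, and take the supremum over $y_0$.
\end{proof}

\subsection{The transverse variables}

Lemma~\ref{lem:energy} with $L=1$ and $t_1=0$ gives
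\begin{equation}\label{eq:global}
\|w\|_{m,1}\lesssim h^2\tau^{-7/4}\quad\text{on }[0,t^\dagger].
\end{equation}
Choose an integer $j_0$ with $2^{j_0}\ge n+1$, and set $L_j=\mu^{2^{j-j_0}}$ for $1\le j\le j_0+1$. Thus $L_{j+1}=L_j^2$, $L_{j_0}=\mu$ and $L_{j_0+1}=\mu^2$. We claim that for $1\le j\le j_0+1$,
\begin{equation}\label{eq:induction}
\|w\|_{m-jn,0}\lesssim\mu^6\tau^{-5/4}\quad\text{whenever }t\le t^\dagger\text{ and }\tau\ge L_j.
\end{equation}
For $j=1$, \eqref{eq:global} and \eqref{eq:sobolev} give the bound $\mu^7\tau^{-(n+6)/4}$. This suffices, since $\tau^{(n+1)/4}\ge\mu$.

Assume \eqref{eq:induction} for some $j\le j_0$. Apply Lemma~\ref{lem:energy} with $L=L_j$, starting from the time when $\tau=L_j$. For $L_j^2\le\tau\le L_j$, we get
\[
\|w\|_{m-jn,L_j}\lesssim\frac{L_j}\tau\,\mu^6L_j^{-5/4}+\mu^7\tau^{-7/4}\lesssim\mu^6\tau^{-5/4}.
\]
As $L_j\le\tau^{1/2}$, \eqref{eq:sobolev} now involves no loss in $\tau$, and \eqref{eq:induction} holds for $j+1$.

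Take $m$ so large that $m-(j_0+1)n\ge m/2+2$. By \eqref{eq:induction} and \eqref{eq:sobolev},
\begin{equation}\label{eq:wfinal}
\|\p^\gamma w\|_{L^\infty}\lesssim\mu^6\tau^{-2-[\gamma]/2}\le\mu\,\tau^{(1-[\gamma])/2},\qquad|\gamma|\le\tfrac m2+1.
\end{equation}
For small $h$, this improves \eqref{eq:boot}, so $t^\dagger=t_*+K\mu^2$. The function $\widetilde\bu$ does not depend on $m$. Therefore \eqref{eq:global} and \eqref{eq:wfinal} hold at every order.

\subsection{Restoring the dispersion}\label{sec:restore}

By \eqref{eq:global}, $\|\nabla^k\widetilde\bu\|_{L^2}\lesssim\mu^{-3k}$ for every $k\ge1$. Since $\ell/\mu^3\approx h^{1/14}$, $\widetilde\bu$ solves the exact system \eqref{eq:system} up to an error which is $\Oo(h^\infty)$ in every $H^k$.

Fix $k\ge n+5$. Let $z=\bu-\widetilde\bu$, and use Cartesian derivatives, with no weight:
\[
N=\sum_{|\gamma|\le k}\mu^{3|\gamma|}\big\|S(\bu)^{1/2}\p_x^\gamma z\big\|_{L^2}.
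\]
By \eqref{eq:coeff} and \eqref{eq:wfinal},
\[
|\p_x^\beta\nabla\widetilde\bu|+|\p_x^\beta P|\lesssim\tau^{-1}\mu^{-3|\beta|}.
\]
As long as $\|z\|_{H^k}\le1$, the equation also gives $\p_t\bu=\Oo(1/\tau)$, because $h\lesssim\mu^3$. The operator $I\Delta$ commutes with $\p_x^\gamma$ and is skew-adjoint. The standard symmetric hyperbolic estimate therefore reads
\[
\dot N\le\frac{C_k}\tau N+\Oo(h^\infty),\qquad N(0)=0.
\]
Hence $N\lesssim\mu^{-2C_k}\Oo(h^\infty)=\Oo(h^\infty)$. By continuity, $\bu$ exists on the whole interval, and $z=\Oo(h^\infty)$ in every $H^k$. The same holds for its time derivatives, by the equations. With \eqref{eq:wfinal}, this proves Proposition~\ref{prop:stab}, hence Theorem~\ref{theo:main}.\qed

\section{Proofs of Corollary~\ref{cor:rates} and Proposition~\ref{prop:riemann}}\label{sec:cor}

\subsection{Rates of convergence}

Let $t\le t_*$. On $\mathcal N$, we have $|\eta^h-\eta^0|\lesssim h^2d^{-6}$. This is \eqref{eq:e} where $d\ge2R\mu$; elsewhere, both functions are $\Oo(\mu)$. By \eqref{eq:stab}, on all of $[0,t_*]\times\R^n$,
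\[
\big||\alpha|^2-a^2\big|+|\tv-v|+h|P|\lesssim h^2d^{-6}+\mu^6\tau^{-2}\lesssim\mu,
\]
and also $|\alpha-a|\lesssim\mu$, $|\nabla\alpha|\lesssim\mu^{-2}$. This gives the last two upper bounds.

For the first one, differentiate $\varphi-\phi$ along the lines of constant velocity $(1+\sup|\sigma_t|)e_1$, on which $d\xi/dt\ge1$. By \eqref{eq:phase} and \eqref{eq:euler},
\[
|\varphi-\phi|\lesssim\int_\R\frac{h^2\,d\xi}{(\mu^3+|\xi|)^2}+\int_0^{t_*}\frac{\mu^6\,dt}{\tau^2}\lesssim\mu^4.
\]
Since $\mu^4/h\approx h^{1/7}$, the first upper bound follows.

For the lower bounds, take $t=t_*$, $y=0$ and $X$ bounded. By Theorem~\ref{theo:main} and Lemma~\ref{lem:root},
\[
(\rho^h-\rho,\ v_1^h-v_1)=-\frac\mu\Gamma\,(\sU-\sH)(X,0)\,\Big(\frac{\rho_*}{c_*},1\Big)+\Oo(\mu^2).
\]
The function $\sH(\cdot,0)$ is not smooth, so $(\sU-\sH)(\cdot,0)$ is bounded away from zero on some interval. This gives the second lower bound. The argument of $u^he^{-i\phi/h}$ has $x_1$-derivative $(v_1^h-v_1)/h$. It therefore varies by an amount $\approx\mu^4/h$ across that interval, which gives the first lower bound. The third one follows by differentiating \eqref{eq:main}.\qed

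\subsection{Riemann invariants}

The expansion of $R_+^h$ is contained in \eqref{eq:main}. For $R_-^h$, we work in $\mathcal N'$, and view $R_-$ as a function of $(a,v)$.

Let $Z=R_-(W)$. For $t\le t_*$, the equation $E=0$ implies $(v-c-\Xi_t)Z_\eta+JZ_t=0$. Hence $Z_\eta=O_2$ and $Z=v_*+\beta_*(t-t_*)+O_3$. The derivative of $R_-$ at $U_*$ along $r'$ is $-1/(8c_*^2\Gamma)$. Thus $R^\sharp_-=R_-(U^{\rm loc})$ satisfies
\[
R_-^\sharp-Z(t,\eta^h)+\frac{h^2\eta^\sU_{\xi\xi}}{8c_*^2\Gamma}\in h^2\Sigma^{-4},\qquad\p_\xi R_-^\sharp=\Oo\big(1+h^2d^{-8}\big).
\]
By \eqref{eq:XT}, $R^\sharp_-$ has the announced expansion. It remains to show that $z=R_-^h-R_-^\sharp$ is $\Oo(\mu^3)$ in the region \eqref{eq:window}.

The pair $(|u^h|,v^h)$ solves $\cE=(0,\p_xQ^h)$, with $Q^h=h^2\p_x^2|u^h|/(2|u^h|)$, and its difference with $U^{\rm loc}$ satisfies \eqref{eq:stab}. So $Q=Q^h-hP$ obeys
\[
|Q|+\tau|\p_tQ|\lesssim h^2\mu^6\tau^{-5}\lesssim\mu^3.
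\]
Let $\nu=v^h-c(\rho^h)-\sigma_t$. It is close to $-2c_*$, and its first derivatives are $\Oo(1/\tau)$. By Lemma~\ref{lem:local},
\[
(\p_t+\nu\p_\xi)z=\p_\xi Q+\Oo\big(\mu^6\tau^{-2}|\p_\xi R^\sharp_-|+h^2d^{-7}\big),
\]
and therefore
\[
(\p_t+\nu\p_\xi)\Big(z-\frac Q\nu\Big)=\Oo\big(h^2\mu^6\tau^{-6}+\mu^6\tau^{-2}+h^2d^{-7}\big).
\]
Follow a characteristic backward from the region \eqref{eq:window}, for a small fixed time. At its end, $z-Q/\nu=\Oo(\mu^6)$. Since $|d\xi/dt|\approx1$ along it, the three terms on the right-hand side have integrals $\Oo(\mu^3)$, $\Oo(\mu^4)$ and $\Oo(\mu^3)$.\qed

\appendix

\section{Generic breaking in any dimension}\label{sec:examples}

\begin{prop}
Let $n\ge1$, $a_\infty\ge0$ and $\rho_*>0$. Suppose that $f$ is real analytic near $\rho_*$, and that $\Gamma\ne0$. Then there are data with $a_0-a_\infty,\phi_0\in C_c^\infty(\R^n)$ for which the solution to \eqref{eq:euler} breaks generically, at a point where $\rho=\rho_*$.
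\end{prop}

\begin{proof}
We place the singularity at $(0,0)$, and translate time at the end. Near $\rho=\rho_*$, \eqref{eq:euler} is equivalent to
\[
\phi_{tt}+2v\cdot\nabla\phi_t+\nabla^2\phi(v,v)=c^2\Delta\phi,\qquad f(\rho)=-\phi_t-\tfrac12|v|^2.
\]
Use the partial Legendre transform $s=\p_{x_1}\phi$, $\Psi(t,s,y)=sx_1-\phi$. Then $x_1=\Psi_s$, $v=(s,v')$ with $v'=-\nabla_y\Psi$, and $f(\rho)=\Psi_t-\frac12|v|^2$. Where $\Psi_{ss}\ne0$, the equation holds as soon as
\begin{equation}\label{eq:legendre}
\Psi_{st}=s-v'\cdot\nabla_y\Psi_s+\Big(c^2\big(1+|\nabla_y\Psi_s|^2\big)+\Psi_{ss}\mathcal Q\Big)^{1/2},
\end{equation}
where $\mathcal Q=\Psi_{tt}+2v'\cdot\nabla_y\Psi_t+\nabla_y^2\Psi(v',v')-c^2\Delta_y\Psi$. With $\epsilon=\operatorname{sign}\Gamma$, prescribe
\[
\Psi(0,s,y)=-\epsilon\big(s^4+s^2|y|^2\big),\qquad\Psi(t,0,y)=f(\rho_*)t.
\]
At the origin, $v'$, $\nabla_y\Psi_s$, $\Psi_{ss}$ and $\mathcal Q$ vanish. So the differential of the right-hand side of \eqref{eq:legendre} with respect to the second derivatives of $\Psi$ vanishes there. This has two consequences. First, \eqref{eq:legendre} determines, degree by degree, a formal power series solution with the above traces. Second, the hyperplane $\{t+s=0\}$ is non-characteristic. Taking Cauchy data on it from the Taylor polynomial of degree four, the Cauchy--Kovalevskaya theorem gives an analytic solution with the same $4$-jet.

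Differentiating \eqref{eq:legendre} in $s$, we find $\Psi_{sst}=1+c_*c'(\rho_*)/f'(\rho_*)=\Gamma$ at the origin. Conditions (2) and (3) of Definition~\ref{def:cusp} thus hold with $\eta=-\epsilon s$, $\Xi=\Psi_s$ and $W=(\sqrt\rho,v)$. We obtain a solution to \eqref{eq:euler} for $t\le0$ near the origin, smooth except at the origin.

For small $\delta>0$, choose data at $t=0$ in $(a_\infty,0)+C_c^\infty$ which agree with this local solution $(a,\phi)$ on $\{\delta\le|x|\le4\delta\}$. Solve \eqref{eq:euler} backward with these data. By finite speed of propagation, the two solutions agree on $\{2\delta\le|x|\le3\delta\}$ for $-t_*\le t\le0$, if $t_*$ is small. We glue the local solution, inside, to the smooth one, outside.
\end{proof}

\section{Application: generalized Korteweg--de Vries equations}\label{sec:gkdv}

The method also proves the conjecture for scalar equations of the type studied numerically in \cite{DGK11}. Let $\lambda\in C^\infty(\R;\R)$, $\beta\in\R$ and $u_0\in H^\infty(\R;\R)$, and consider
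\begin{equation}\label{eq:gkdv}
\p_tu^h+\lambda(u^h)\p_xu^h+h^2\p_x^3u^h+\beta h^4\p_x^5u^h=0\quad;\quad u^h_{|t=0}=u_0.
\end{equation}

\begin{prop}
Let $\lambda_0=\lambda\circ u_0$. Suppose that $\lambda_0'$ attains a negative minimum at a single point $x_0$, with $\lambda_0'''(x_0)>0$. Set
\[
t_*=-1/\lambda_0'(x_0),\quad u_*=u_0(x_0),\quad\kappa=t_*^4\lambda_0'''(x_0),\quad\mu=(12h^2/\kappa^2)^{1/7},
\]
and $\xi=x-x_0-t\lambda(u_*)$. For every $K>0$ and $h$ small, the smooth solution to \eqref{eq:gkdv} exists on $[0,t_*+K\mu^2]$. For $|t-t_*|\le K\mu^2$ and $|\xi|\le K\mu^3$,
\[
u^h(t,x)=u_*+\frac\mu{\lambda'(u_*)}\,\sU\Big(\frac\xi{\kappa\mu^3},\frac{t-t_*}{\kappa\mu^2}\Big)+\Oo\big(h^{4/7}\big).
\]
\end{prop}

\begin{proof}
The method of characteristics gives \eqref{eq:normal}, with
\[
\Xi=x_0-t_*\eta+t\lambda_0(x_0-t_*\eta),\qquad W=u_0(x_0-t_*\eta),\qquad r=1/\lambda'(u_*).
\]
Define $\eta^\sU=\mu\sU(\xi/(\kappa\mu^3),(t-t_*)/(\kappa\mu^2))$, which solves $\eta_t+\eta\eta_\xi+h^2\eta_{\xi\xi\xi}=0$. Define $\eta^h$ as before, and $u^\sharp=\chi W(t,\eta^h)+(1-\chi)\widetilde U$; neither correctors nor a gauge are needed. By \eqref{eq:chain} and the proof of \eqref{eq:brackets}, the first order part of \eqref{eq:gkdv} applied to $W(t,\eta^h)$ is $-h^2\eta^\sU_{\xi\xi\xi}r$, modulo $h^2\Sigma^{-7}$. The third order term cancels it, and the fifth order term belongs to $h^4\Sigma^{-14}\subset h^2\Sigma^{-7}$. So \eqref{eq:coeff}, \eqref{eq:slope} and \eqref{eq:Rnorm} hold, with $P=0$.

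Section~\ref{sec:stab} now applies with $S=1$ and $\cD=-(h^2\p_x^3+\beta h^4\p_x^5)\vartheta(-i\ell\p_x)$. Since $\cA_*=0$, we may take $\Lambda=0$. Both left-hand sides in Lemma~\ref{lem:comm} then vanish, because $\cD$ is skew-adjoint and commutes with $\p^\gamma$. In \S\ref{sec:restore}, the full dispersion is again skew-adjoint with constant coefficients. We obtain \eqref{eq:stab}, and the result follows.
\end{proof}

\end{document}
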